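\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\go}{\mathring{\mathfrak{g}}}
\newcommand{\no}{\mathring{\mathfrak{n}}}
\newcommand{\ho}{\mathring{\mathfrak{h}}}
\newcommand{\mc}{\mathcal}
\newcommand{\ot}{\otimes}
\newcommand{\td}{\tilde}
\newcommand{\vep}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

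\title[Categorification of Kirillov-Reshetikhin modules]
{Quiver Hecke algebras and categorification of Kirillov-Reshetikhin modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{quantum affine algebra, Kirillov-Reshetikhin module, quiver Hecke algebra, 2-representation}
\subjclass[2010]{17B37, 17B67, 05E10}

\begin{abstract}
We categorify the Kirillov-Reshetikhin modules $W^{(r)}_{s,a}$ of the quantum loop algebra for all untwisted affine types, all nodes $r$ and all $s\ge1$. We construct a finite-dimensional graded algebra whose projective modules carry an action of the affine Kac-Moody 2-category, and prove that their Grothendieck group is $W^{(r)}_{s,a}$. It follows that $W^{(r)}_{s,a}$ has a perfect basis on which all Chevalley generators, including $e_0$ and $f_0$, act with coefficients in $\Z_+[q,q^{-1}]$.
\end{abstract}

\maketitle

\section{Introduction}

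Fix an untwisted affine Kac-Moody algebra $\g$ with Dynkin nodes $0,1,\dots,n$, and write $U_q(\g)$ for its quantum loop algebra over $\bk=\C(q)$. The Kirillov-Reshetikhin (KR) modules $W^{(r)}_{s,a}$, where $1\le r\le n$, $s\ge1$ and $a\in\bk^\times$, are a basic family of finite-dimensional simple $U_q(\g)$-modules. Their $q$-characters solve the $T$-system \cite{Na,H}. As $s\to\infty$ they converge to the negative prefundamental representations of Hernandez and Jimbo \cite{HJ}, whose duals give Baxter's $Q$-operators \cite{FH}.

Starting from the combinatorics of KR crystals, Jang, Kwon and Park \cite{JKP} realized the prefundamental representations at the minuscule nodes of types $A_n^{(1)}$ and $D_n^{(1)}$ on a unipotent quantum coordinate ring. In their model $e_i$ acts by a $q$-derivation for $i\ne0$, and $e_0$ acts by multiplication with a dual PBW vector. As they point out, this ring is categorified by modules over a quiver Hecke algebra. There derivations become restriction functors and multiplication becomes convolution. This suggests that the whole affine action should come from functors. One would like this for the KR modules themselves, on which the $f_i$ also act, and at every node.

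Integrable highest weight modules are categorified by cyclotomic quiver Hecke algebras \cite{KK,W17}, which give 2-representations of the Kac-Moody 2-category of Khovanov-Lauda and Rouquier \cite{KL3,R08}. This does not apply to a KR module, which has level zero and no highest weight vector for the affine Borel subalgebra. Webster \cite{W15,W16} reached level zero by categorifying tensor products of a highest and a lowest weight module, but these are infinite-dimensional. For finite-dimensional modules, Kvinge and Vazirani \cite{KV} found the crystal $B^{1,1}$ in the branching rules of cyclotomic quiver Hecke algebras, and Mackaay, Macpherson and Vaz \cite{MMV} lifted the evaluation map of type $A_2^{(1)}$ to a homotopy category. As far as we know, no 2-representation with Grothendieck group $W^{(r)}_{s,a}$ has been constructed for general $r$ and $s$.

In this paper we construct one for every untwisted $\g$ and all $r$, $s$. We obtain a finite-dimensional graded algebra $A^{(r)}_s$ such that the Kac-Moody 2-category of $\g$ acts on its graded projective modules, and
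\begin{equation}\label{eq:main}
\bk\ot_{\Z[q^{\pm1}]}K_0\big(A^{(r)}_s\text{-gproj}\big)\cong W^{(r)}_{s,a}
\end{equation}
as $U_q(\g)$-modules for some $a$ (Theorem \ref{thm:main}). In particular all $e_i$ and $f_i$ $(0\le i\le n)$ lift to exact biadjoint functors on $A^{(r)}_s$-modules.

As a consequence, $W^{(r)}_{s,a}$ has a basis on which all Chevalley generators act with coefficients in $\Z_+[q^{\pm1}]$. The simple $A^{(r)}_s$-modules form a finite connected regular crystal with the character of $W^{(r)}_{s,a}$. The construction is the same in all types, whereas the constructions of KR crystals in \cite{OS,NS,JS} depend on the type or the node. At the nodes considered in \cite{JKP}, the algebra $A^{(r)}_s$ is Morita equivalent to a cyclotomic quiver Hecke algebra of finite type, and $e_0$ lifts to convolution with a fixed module.

The idea is as follows. In $W^{(r)}_{s,a}$ the weight space of weight $s\varpi_r-\alpha_r$ is a line. Hence a monomial $Y$ in the $e_i$ of weight $\delta-\alpha_r$ acts on the highest weight vector $u$ as a multiple of $f_r$. We lift this relation to an isomorphism $Yu\cong F_ru$. Such an isomorphism exists in an ungraded 2-representation $\mc G$, made of $s$ copies of a fundamental 2-representation with distinct eigenvalues of the dots. We filter the morphisms of $\mc G$ by degree, give this isomorphism degree $0$, and pass to the associated graded category. The main point is that the result is not zero (Theorem \ref{thm:nonzero}). Its Grothendieck group is then shown to be cyclic, and is identified through the known presentation of the classical limit of $W^{(r)}_{s,a}$.

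Several ingredients are adapted from earlier work. Lemma \ref{lem:furl} is a case of Webster's furling \cite[Theorem B]{W16} (see also \cite{BSW}), which we reprove because we need explicit formulas. The degeneration imitates the fusion product of Feigin and Loktev \cite{FL}. Lemma \ref{lem:ext} is a categorical form of an argument of Akasaka and Kashiwara \cite{AK}, and Lemma \ref{lem:mackey} is close to the analysis of imaginary semicuspidal algebras in \cite{KM}. The first step of Proposition \ref{prop:fund} follows Kashiwara's theory of extremal weight modules \cite{K} in the setting of \cite{W15}, and we claim no novelty for it; see also \cite{Le} for the crystal of the categorified quantum group.

Section \ref{sec:pre} collects the facts we use on KR modules and 2-representations. In Section \ref{sec:zero} we develop tools for level zero and construct the fundamental 2-representations in symmetric types (Proposition \ref{prop:fund}). In Section \ref{sec:cat} we prove \eqref{eq:main}. Section \ref{sec:app} contains the applications (Corollaries \ref{cor:pos}--\ref{cor:min}).

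\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We write $\Z_+=\{0,1,2,\dots\}$, $I=\{1,\dots,n\}$ and $\hat I=I\sqcup\{0\}$. Let $(a_{ij})_{i,j\in\hat I}$ be the Cartan matrix of $\g$, and let $\go=\no^-\oplus\ho\oplus\no^+$ be the simple Lie algebra attached to $I$. The simple roots, simple coroots, fundamental weights and Weyl group of $\g$ are $\alpha_i$, $h_i$, $\Lambda_i$ and $W$. The null root is $\delta=\alpha_0+\theta=\sum_i a_i\alpha_i$. Let $\ell\in\{1,2,3\}$ be the lacing number. We put $(\alpha_i,\alpha_i)=2d_i$, where $d_i=1$ if $\alpha_i$ is short and $d_i=\ell$ if it is long. We call $\g$ symmetric if $\ell=1$.

Weights are taken modulo $\delta$ unless stated otherwise. The level zero weights then form the weight lattice of $\go$, with fundamental weights $\varpi_i$. We write $\mu\le\lambda$ if $\lambda-\mu\in\sum_{i\in I}\Z_+\alpha_i$. A $\g$-module means a $[\g,\g]$-module. At level zero it is a module over $L\go=\go\ot\C[t^{\pm1}]$, where $e_0=f_\theta\ot t$ and $f_0=e_\theta\ot t^{-1}$ for a Chevalley basis of $\go$.

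\subsection{Kirillov-Reshetikhin modules}
The module $W^{(r)}_{s,a}$ is the simple $U_q(\g)$-module whose $r$-th Drinfeld polynomial is $\prod_{k=0}^{s-1}(1-aq^{2d_rk}z)$, the others being $1$. Changing $a$ only rescales $e_0$ and $f_0$. We use two known facts.

\begin{prop}\label{prop:KR}\
\begin{enumerate}
\item A finite-dimensional simple $U_q(\g)$-module of type 1 and highest weight $s\varpi_r$, whose weight space of weight $s\varpi_r-\alpha_r$ is one-dimensional, is isomorphic to some $W^{(r)}_{s,a}$.
\item The $\go[t]$-module generated by a vector $u$ of weight $s\varpi_r$ subject to
\[
\no^+[t]u=(\ho\ot t\C[t])u=0,\quad f_iu=0\ \ (i\in I\setminus\{r\}),\quad f_r^{s+1}u=(f_r\ot t)u=0
\]
has the same dimension as $W^{(r)}_{s,a}$.
\end{enumerate}
\end{prop}

Part (1) reduces to $\mathfrak{sl}_2$ by \cite[Lemma 2.3]{CP96}. There the dimension in question is the number of $q$-strings in the Drinfeld polynomial \cite{CP91}. Part (2) is the case of one factor in \cite[Theorem B]{N}, and goes back to \cite{Ch,ArK,DK}.

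\subsection{Quiver Hecke algebras and 2-representations}
Orient each edge of the Dynkin diagram. For $i\ne j$, put $P_{ij}(x,x')=x^{-a_{ij}}-x'^{\,-a_{ji}}$ if $i\to j$, and $P_{ij}=1$ otherwise. In type $A_1^{(1)}$ we take instead one arrow in each direction and $P_{01}=P_{10}=x-x'$. The quiver Hecke algebra $R_m$ \cite{KL1,KL2,R08} is the algebra of operators on $\bigoplus_{\nu\in\hat I^m}\C[x_1,\dots,x_m]1_\nu$ generated by the $1_\nu$, the \emph{dots} $x_a$ and the \emph{crossings}
\[
\tau_a1_\nu=\begin{cases}(x_a-x_{a+1})^{-1}(s_a-1)1_\nu&\text{if }\nu_a=\nu_{a+1},\\
s_aP_{\nu_a\nu_{a+1}}(x_a,x_{a+1})1_\nu&\text{otherwise.}\end{cases}
\]
Here $s_a$ permutes both the variables and the letters of $\nu$. The grading is $\deg x_a1_\nu=2d_{\nu_a}$ and $\deg\tau_a1_\nu=-(\alpha_{\nu_a},\alpha_{\nu_{a+1}})$. We write $R=\bigoplus_mR_m$, and $R(\beta)$ for the block with $\sum_a\alpha_{\nu_a}=\beta$.

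A \emph{2-representation} of $\g$ \cite{R08} is an additive $\C$-linear category $\mc C=\bigoplus_\mu\mc C_\mu$ with the following data:
\begin{itemize}
\item functors $E_i:\mc C_\mu\to\mc C_{\mu+\alpha_i}$ and $F_i:\mc C_\mu\to\mc C_{\mu-\alpha_i}$ $(i\in\hat I)$, with adjunctions $\eta:1\to F_iE_i$ and $\vep:E_iF_i\to1$;
\item morphisms $x:E_i\to E_i$ and $\tau:E_iE_j\to E_jE_i$ which define an action of $R_m$ on the sum of the functors $E_\nu=E_{\nu_1}\cdots E_{\nu_m}$.
\end{itemize}
One requires that $\sigma_{ij}=(F_jE_i\vep)(F_j\tau F_j)(\eta E_iF_j):E_iF_j\to F_jE_i$ be invertible for $i\ne j$. One also requires that on $\mc C_\mu$, with $m=\mu(h_i)$, the map
\begin{equation}\label{eq:rho}
\rho=\begin{cases}(\sigma_{ii},\vep,\vep x,\dots,\vep x^{m-1}):E_iF_i\to F_iE_i\oplus1^{\oplus m}&(m\ge0),\\
(\sigma_{ii},\eta,x\eta,\dots,x^{-m-1}\eta):E_iF_i\oplus1^{\oplus-m}\to F_iE_i&(m\le0)\end{cases}
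\end{equation}
be invertible. The same definitions apply to direct sums of affine Lie algebras.

Equivalently, $\mc C$ is a module over the Kac-Moody 2-category, which agrees with that of Khovanov and Lauda by \cite{Br}. Let $\mc U$ be the graded idempotent completion of this 2-category. Its 1-morphisms are summands of direct sums of shifted words in the $E_i$ and $F_i$, and its spaces of 2-morphisms are graded. The \emph{content} of a word is its weight in the root lattice, not reduced modulo $\delta$.

We call $\mc C$ \emph{admissible} if it is idempotent complete, its Hom spaces are finite-dimensional, and all $E_i$, $F_i$ are locally nilpotent. In a \emph{graded} 2-representation there is a shift functor, Hom denotes the sum over all degrees, and 2-morphisms act with their degrees. The dots are nilpotent on a graded admissible 2-representation. Let $K(\mc C)$ be the complex vector space whose basis is the set of indecomposable objects, up to isomorphism and shift.

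We use the following facts. For (U1)--(U3) see \cite{KL3,Br,BD}, and for (U4) see \cite{KK,R12,W17}.
\begin{enumerate}
\item[(U1)] There are second adjunctions $\eta':1\to E_iF_i$ and $\vep':F_iE_i\to1$. At weight $\mu$, the maps $\vep,\eta'$ have degree $d_i(1-\mu(h_i))$, and $\eta,\vep'$ have degree $d_i(1+\mu(h_i))$.
\item[(U2)] Spaces of 2-morphisms are bounded below in degree, and vanish between words of different contents. The algebra $\End(1_\mu)$ lies in non-negative degrees, and its degree $0$ part is spanned by the identity. The 2-morphisms $E_\nu1_\mu\to E_{\nu'}1_\mu$ are spanned by products of elements of $1_{\nu'}R1_\nu$ and $\End(1_\mu)$.
\item[(U3)] There are divided powers $E_i^{(m)}$, $F_i^{(m)}$, and the relations of the quantum group lift to isomorphisms in $\mc U$. So $K(\mc C)$ is an integrable $\g$-module for admissible $\mc C$. If $\mc C$ is also graded and of level zero, then $\bk\ot K_0(\mc C)$ is a $U_q(\g)$-module.
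\item[(U4)] For dominant $\Lambda$, the graded projective modules over the cyclotomic quotient $R^\Lambda$ form a graded admissible 2-representation. It has $K=V(\Lambda)$, and its highest weight object has endomorphism algebra $\C$. By symmetry the same holds for the lowest weight module $V(-\Lambda)$.
\end{enumerate}

\begin{lem}\label{lem:sl2}
Let $\mc C$ be an admissible 2-representation with nilpotent dots, and fix a node $i$.
\begin{enumerate}
\item The subspaces $e_iK(\mc C)$ and $f_iK(\mc C)$ are spanned by classes of indecomposable objects.
\item Replace $x$ on $E_i$ and $\tau$ on $E_iE_i$ by another pair which satisfies the nil-Hecke relations, and for which $x$ has a single eigenvalue. Then \eqref{eq:rho} is still invertible.
\end{enumerate}
\end{lem}
\pf Every word in $E_i$ and $F_i$ is a summand of a sum of words $F_i^aE_i^b$. So any object generates under $E_i$ and $F_i$ a subcategory with finitely many indecomposables. This is the category of projective modules over a finite-dimensional algebra, and $E_i$, $F_i$ extend to exact biadjoint functors on all its finite-dimensional modules. Now (2) is \cite[Theorem 5.27]{CR} in the form \cite[Theorem 4.12]{R12}. By \cite[Proposition 5.20]{CR}, the kernels of $[E_i]$ and $[F_i]$ on the Grothendieck group of finite-dimensional modules are spanned by classes of simple modules. Part (1) is the dual statement. \qed

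\section{Level zero 2-representations}\label{sec:zero}

\subsection{Extremal objects}
For an indecomposable object $M$, let $\delta_M$ be the linear form on $K(\mc C)$ which gives the coefficient of $[M]$.

\begin{lem}\label{lem:ext}
Let $\mc C$ be a graded admissible 2-representation of level zero, and put $K=K(\mc C)$. Let $\xi$ be a linear form on $K$ which is supported in one $\go$-dominant weight $\mu$ and vanishes on $L\no^-K$. Let $M$ be indecomposable with $\xi([M])\ne0$. Then $M$ is not a summand of $XN$ for any 1-morphism $X$ and any object $N$ whose weight is not $\le\mu$.
\end{lem}
\pf Call a form supported in one weight $\nu$ \emph{extremal} if it vanishes on $\g_\beta K$ for all real roots $\beta$ with $(\beta,\nu)\le0$. If $(\beta,\nu)=0$, then $\g_\beta K$ and $\g_{-\beta}K$ have the same component of weight $\nu$. So for dominant $\nu$, being extremal is equivalent to vanishing on $L\no^-K$.

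Consider the translates of a form under products of the operators $\dot s_i=\exp(f_i)\exp(-e_i)\exp(f_i)$. Every real root is conjugate to a simple root. Hence a form is extremal if and only if each translate, of weight $\nu$ say, satisfies
\begin{equation}\label{eq:ext}
\text{it vanishes on $f_iK$ if $\nu(h_i)\ge0$, and on $e_iK$ if $\nu(h_i)\le0$}\qquad(i\in\hat I).
\end{equation}

Let $m=\nu(h_i)\ge0$. Up to sign, $\dot s_i$ induces the mutually inverse maps $f_i^{(m)}$ and $e_i^{(m)}$ between $K_\nu/f_iK_{\nu+\alpha_i}$ and $K_{s_i\nu}/e_iK_{s_i\nu-\alpha_i}$. By Lemma \ref{lem:sl2}(1), these quotients have bases of indecomposable objects. In these bases both matrices have entries in $\Z_+$, so they are permutation matrices.

Also by Lemma \ref{lem:sl2}(1), if a form satisfies \eqref{eq:ext}, then so does $\delta_{M'}$ for each $M'$ on which it is non-zero. By induction on the number of factors $\dot s_i$, each translate of $\delta_M$ is therefore $\pm\delta_{M'}$, where the corresponding translate of $\xi$ is non-zero on $M'$. Thus $\delta_M$ is extremal, and it vanishes on $L\no^-K$.

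Let $N$ have weight $\nu\not\le\mu$. By the PBW theorem, $U(L\go)[N]$ lies in $L\no^-K+\sum_{\nu'\ge\nu}K_{\nu'}$. So $\delta_M$ vanishes on it. \qed

\subsection{Furling}\label{subsec:furl}
Choose distinct $C_1,\dots,C_s\in\C^\times$. Consider the quiver whose vertices are the pairs $(i,c)$ with $i\in\hat I$ and $c^{\ell/d_i}\in\{C_1,\dots,C_s\}$, and which has an arrow $(i,c)\to(j,c')$ when $i\ne j$ and $P_{ij}(c,c')=0$. It has one component for each $C_k$, and each component is the diagram of a symmetric affine Lie algebra $\td\g$. If $\ell=1$, then $\td\g=\g$. Otherwise the short nodes are repeated $\ell$ times, and
\[
(\g,\td\g)=(B_n^{(1)},D_{n+1}^{(1)}),\quad(C_n^{(1)},A_{2n-1}^{(1)}),\quad(F_4^{(1)},E_6^{(1)}),\quad(G_2^{(1)},D_4^{(1)}).
\]
We mark the data of this quiver by a tilde. Thus $\td P$ is $x-x'$ for an arrow and $1$ otherwise. Weights restrict to $\g$ by $h_i=\sum_c\td h_{i,c}$, and $\td\alpha_{i,c}$ restricts to $\alpha_i$.

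Let $\mc G$ be an admissible 2-representation of $\td\g^{\oplus s}$ with nilpotent dots. Put $E_i=\bigoplus_cE_{i,c}$ and $F_i=\bigoplus_cF_{i,c}$, with the direct sums of the adjunctions. Define $x$ on $E_{i,c}$ by requiring that $x-c$ be nilpotent and $x^{\ell/d_i}=c^{\ell/d_i}(1+\td x)$. Define $\tau$ on $E_{i,c}E_{j,c'}$ by
\begin{equation}\label{eq:furl}
\tau=\begin{cases}
\td\tau\cdot P_{ij}(x_1,x_2)/\td P(\td x_1,\td x_2)&\text{if }i\ne j,\\
\td\tau\cdot(\td x_1-\td x_2)/(x_1-x_2)&\text{if }i=j,\ c=c',\\
(x_1-x_2)^{-1}(\td\tau-1)&\text{if }i=j,\ c\ne c'.
\end{cases}
\end{equation}
Each fraction here is an invertible power series in $\td x_1,\td x_2$.

\begin{lem}\label{lem:furl}
These data make $\mc G$ an ungraded admissible 2-representation of $\g$. For each object $M$, the algebras $R_m$ and $\td R_m$ have the same image in $\End(\bigoplus_\nu E_\nu M)$.
\end{lem}
\pf Complete the polynomial representation of $R_m$ at the points $(c_1,\dots,c_m)$ for which all $(\nu_a,c_a)$ are vertices. In the coordinates $\td x_a$ this is the completed polynomial representation of $\td R_m$, and \eqref{eq:furl} holds in it. The completion of $\td R_m$ acts faithfully there. So \eqref{eq:furl} defines an action of $R_m$. The projections to the summands and the $\td x_a$ act as polynomials in the $x_a$, and \eqref{eq:furl} can be solved for $\td\tau$. This proves the second assertion.

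For $(i,c)\ne(j,c')$, the component $E_{i,c}F_{j,c'}\to F_{j,c'}E_{i,c}$ of $\sigma_{ij}$ is $\td\sigma$ times an invertible power series in the dots. So it is invertible. The only other non-zero components occur for $i=j$, and they map $\bigoplus_cE_cF_c$ to $\bigoplus_cF_cE_c$, where we omit $i$. It remains to prove that \eqref{eq:rho} is invertible on these summands.

Fix objects $N$ and $M$, with $M$ of weight $\td\mu$. Put $m_c=\td\mu(\td h_{i,c})$, $m=\sum_cm_c$, and
\[
V=\Hom(N,M),\quad V'=\bigoplus_c\Hom(N,E_cF_cM),\quad V''=\bigoplus_c\Hom(N,F_cE_cM).
\]
Let $x$ act on $V'$ and $V''$ by the dot on $E$. The relation $\tau x_2-x_1\tau=1$ gives $\sigma x-x\sigma=\eta\vep$ as maps $V'\to V''$. Let $w$ be a variable, acting on $V'$ and $V''$ by $x$. Then
\[
\mc E=\{\,(p,g)\in V'\oplus V(w)\mid g-\vep(w-x)^{-1}p\in V[w]\,\}
\]
is a $\C[w]$-module, and the following map $\pi:\mc E\to V''$ is $\C[w]$-linear:
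\[
\pi\Big(p,\ \vep(w-x)^{-1}p+\sum_kv_kw^k\Big)=\sigma p-\sum_kx^k\eta v_k.
\]

Expand $g$ at $w=\infty$. The map induced by \eqref{eq:rho} is bijective if and only if $\pi$, together with the coefficients of $w^k$ in $g$ for $k\ge-m$, gives a bijection $\mc E\to V''\oplus\bigoplus_{k\ge-m}Vw^k$. This is equivalent to the following condition.
\begin{enumerate}
\item[$(*)$] The map $\pi$ is onto, and $(p,g)\mapsto g$ identifies $\ker\pi$ with $\Theta(w)V[w]$ for some $\Theta(w)\in\End(V)(w)$ of the form $w^{-m}(1+O(w^{-1}))$.
\end{enumerate}

By Lemma \ref{lem:sl2}(2), condition $(*)$ holds for each single $c$, with $m_c$, $\pi_c$ and $\Theta_c$ in place of $m$, $\pi$ and $\Theta$. The series $\Theta_c$ is unique, and it is natural in $N$ and $M$. So its coefficients are central elements of $\End(M)$, and the $\Theta_c$ commute with each other. Moreover $\Theta_c$ is regular and invertible at every finite $w\ne c$.

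The localization of $\pi$ at $w=c$ is that of $\pi_c$. At any other point, $\mc E$ agrees with $V[w]$ and $V''$ vanishes. Hence $(*)$ holds with $\Theta=\prod_c\Theta_c$. \qed

\medskip
We apply this to tensor products. Let $\mc C^1,\dots,\mc C^s$ be graded admissible 2-representations of $\td\g$, and forget the gradings. Let $\mc C^1\ot\cdots\ot\mc C^s$ be the additive idempotent completion of the category whose Hom spaces are the tensor products of theirs. It is a 2-representation of $\td\g^{\oplus s}$, in which a crossing between two different factors is the tautological isomorphism. By Lemma \ref{lem:furl} it is a 2-representation of $\g$.

\subsection{Degeneration}\label{subsec:gr}
Let $\mc G$ be an ungraded admissible 2-representation, and let $u\in\mc G_\lambda$ satisfy $\End(u)=\C$. Let $\Phi$ be a set of morphisms $Xu\to X'u$, for given 1-morphisms $X,X'\in\mc U1_\lambda$.

For any $X,X'\in\mc U1_\lambda$, consider the composites $Xu\to X'u$ of homogeneous 2-morphisms and of morphisms $M\phi$, where $M$ is a 1-morphism and $\phi\in\Phi$. The \emph{degree} of such a composite is the sum of the degrees of its 2-morphisms. Let $\mathsf F_d(X,X')\subset\Hom(Xu,X'u)$ be the span of the composites of degree at most $d$.

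We define $\gr(\mc G,u,\Phi)$ to be the graded idempotent completion of the category with objects $X\in\mc U1_\lambda$ and morphisms
\[
\Hom(X,X')=\bigoplus_{d\in\Z}\mathsf F_d(X,X')/\mathsf F_{d-1}(X,X').
\]
The relations of $\mc U$ are homogeneous, so $\mc U$ acts on this category. Its Hom spaces are no larger than those of $\mc G$. Hence it is a graded admissible 2-representation. We denote its object $1_\lambda$ again by $u$. This object is non-zero if and only if $\mathsf F_{-1}(1_\lambda,1_\lambda)=0$, and in that case $\End(u)=\C$.

\subsection{Fundamental 2-representations}
By an \emph{ideal} of $\mc U1_\mu$ we mean a graded ideal of this category which is stable under left multiplication by 1-morphisms. It is proper if and only if it does not contain the identity of $1_\mu$. By (U2) there is a unique maximal proper ideal $\mc J$.

\begin{prop}\label{prop:fund}
Let $\g$ be symmetric, and let $\varpi=\varpi_r$. There is a graded admissible 2-representation $\mc L$ with an object $u$ of weight $\varpi$ such that
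\begin{enumerate}
\item all weights of $\mc L$ are $\le\varpi$,
\item $\End(u)=\C$, and every object of weight $\varpi$ is a direct sum of shifts of $u$,
\item a 2-morphism of $\mc U1_\varpi$ acts on $u$ by zero if and only if it lies in $\mc J$.
\end{enumerate}
\end{prop}
\pf \emph{Step 1.} We show that $\mc L'=\mc U1_\varpi/\mc J$ is admissible, that its weights are $\le\varpi$, and that $\End(1_\varpi)=\C$ in $\mc L'$.

Let $\mc G$ be the tensor product of the 2-representations in (U4) for $V(\Lambda_r)$ and $V(-a_r\Lambda_0)$. Let $u$ be the product of the highest and lowest weight objects, and put $\mc X=\gr(\mc G,u,\emptyset)$. By (U2) we have $u\ne0$ in $\mc X$, and $\mathsf F_d(X,X')=0$ for $d\ll0$. So $\mathsf F_{-1}(X,X)$ is a nilpotent ideal of $\mathsf F_0(X,X)$. Hence idempotents and isomorphisms lift from $\mc X$ to $\mc G$, and we obtain a $\g$-module map
\[
K(\mc X)\longrightarrow K(\mc G)=V(\Lambda_r)\ot V(-a_r\Lambda_0).
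\]

The module on the right is generated by the vector $[u]$ of weight $\varpi$, with defining relations $f_i^{1+\delta_{ir}}[u]=e_i^{1+a_r\delta_{i0}}[u]=0$ for $i\in\hat I$ (cf.\ \cite[23.3.6]{Lu}). So it maps onto the simple $\go$-module of highest weight $\varpi$, evaluated at $t=1$. The coefficient of the highest weight vector is a form $\xi$ on $K(\mc X)$ which vanishes on $L\no^-K(\mc X)$, and $\xi([u])\ne0$. By Lemma \ref{lem:ext}, the objects whose weights are not $\le\varpi$ generate a proper ideal. Hence they vanish in $\mc L'$.

The functor $\mc U1_\varpi\to\mc X$ is full, and its kernel is a proper ideal. So $\mc L'$ is a non-zero quotient of $\mc X$. This proves the remaining claims.

\smallskip
\emph{Step 2.} Before reducing modulo $\delta$, the weight $\varpi+\delta$ is conjugate to $\varpi$ by a translation in $W$. Write this translation as a product of simple reflections. Replace each reflection $s_i$, applied to a weight $\nu$, by $F_i^{(m)}$ or $E_i^{(-m)}$ according to the sign of $m=\nu(h_i)$. This gives a 1-morphism $T$ of content $\delta$.

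Let $\mc I$ be the two-sided ideal of $\mc U$ generated by the $1_\nu$ with $(\nu,\nu)>(\varpi,\varpi)$. By (U3), each factor of $T$ is invertible modulo $\mc I$. The weights of $\mc L'$ form a $W$-stable set, so $\mc I1_\varpi\subset\mc J$ by Step 1. Right multiplication by $T$ is an autoequivalence of $\mc U1_\varpi/\mc I1_\varpi$ which commutes with the left action. It preserves the maximal proper ideal, and hence induces an autoequivalence of $\mc L'$. In particular the objects $T^mu$ $(m\in\Z)$ of $\mc L'$ are indecomposable.

\smallskip
\emph{Step 3.} For weight reasons, $[u]\in K(\mc L')$ is killed by $L\no^+$, by $f_i\ot t^a$ for $i\in I\setminus\{r\}$, and by $(f_r\ot t^a)(f_r\ot t^b)$. Applying $e_i$ and $e_r^2$ to the last two relations gives
\[
(h_i\ot t^a)[u]=0\quad(i\ne r),\qquad(h_r\ot t^a)(h_r\ot t^b)[u]=(h_r\ot t^{a+b})[u].
\]
By the PBW theorem, the classes $[Xu]$ for words $X$ of content $m\delta$ span a line. So each such $Xu$ is a direct sum of shifts of $T^mu$.

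\smallskip
\emph{Step 4.} For words $X,X'\in\mc U1_\varpi$ whose contents differ by $k\delta$, put
\[
\Hom_{\mc L}(X,X')=\varinjlim_m\Hom_{\mc L'}(XT^m,X'T^{m+k}).
\]
The transition maps are right multiplication by $T$, and they are bijective by Step 2. Let $\mc L$ be the graded additive idempotent completion of this category. It is a graded admissible 2-representation in which $Tu\cong u$. Properties (1)--(3) follow from Steps 1 and 3. \qed

\section{Categorification of Kirillov-Reshetikhin modules}\label{sec:cat}

We return to an arbitrary untwisted $\g$. Fix $r\in I$ and $s\ge1$, and put $\lambda=s\varpi_r$. Our main theorem is the following.

\begin{thm}\label{thm:main}
There are a graded admissible 2-representation $\mc W=\mc W^{(r)}_s$ of $\g$ and $a\in\bk^\times$ such that
\[
\bk\ot_{\Z[q^{\pm1}]}K_0(\mc W)\cong W^{(r)}_{s,a}
\]
as $U_q(\g)$-modules. The category $\mc W$ is equivalent to that of finitely generated graded projective modules over a finite-dimensional graded algebra $A^{(r)}_s$.
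\end{thm}

The proof occupies the rest of this section.

\subsection{The generic 2-representation}
Choose $z_1,\dots,z_s\in\C^\times$ such that the numbers $C_k=z_k^\ell$ are distinct. Take the quiver for $C=1$ as the diagram of $\td\g$, with extending vertex $(0,1)$. Identify it with the $k$-th component by $(i,c)\mapsto(i,z_k^{d_i}c)$. Let $\mc L$ be given by Proposition \ref{prop:fund} for $\td\g$ and the vertex $(r,1)$. Put
\[
\mc G=\mc L^{\ot s},
\]
and write $u$ also for $u\ot\cdots\ot u$. We allow one modification. For $k\ne l$, the crossing from $E_0E_0$ in factors $(k,l)$ to $E_0E_0$ in factors $(l,k)$ may be multiplied by a scalar $\gamma_{kl}$, where $\gamma_{kl}\gamma_{lk}=1$. This preserves the relations for $\td\g^{\oplus s}$. The scalars will be chosen in Lemma \ref{lem:flip}.

By Lemma \ref{lem:furl}, $\mc G$ is a 2-representation of $\g$. Its weights are $\le\lambda$, and its objects of weight $\lambda$ are direct sums of copies of $u$. For $X\in1_\lambda\mc U1_\lambda$ put
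\[
\Omega(X)=\Hom_{\mc G}(u,Xu).
\]
The map $f\ot f'\mapsto(Xf')\circ f$ identifies $\Omega(X)\ot\Omega(X')$ with $\Omega(XX')$, compatibly with 2-morphisms.

The object $E_\nu u$ is a direct sum over the ways of distributing the letters of $\nu$ among the $s$ factors. The action of $R$ preserves the number of letters in each factor. Let $\psi\in1_\nu R1_\nu$ have degree $d$. On the summand where all letters go to one factor, with parameter $z$, it acts by an element $\psi_z$ of the completion of $\td R$. We claim that $d$ is even and
\begin{equation}\label{eq:scale}
\psi_z=z^{d/2}\psi_1.
\end{equation}
Indeed, by \eqref{eq:furl}, passing from $1$ to $z$ multiplies a dot on $E_i$ by $z^{d_i}$, an $ii$-crossing by $z^{-d_i}$, and an $ij$-crossing by $z^{\deg P_{ij}/2}$. A diagram from $\nu$ to itself has as many $ij$-crossings as $ji$-crossings, and $\deg P_{ij}+\deg P_{ji}=-2(\alpha_i,\alpha_j)$.

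Next we choose the monomial $Y$. Start from $\beta=\alpha_r$. As long as $\beta\ne\theta$, choose $i\in I$ such that $\beta+\alpha_i$ is a root, and move to the top of the $\alpha_i$-string through $\beta$. Reversing this path, the properties of a Chevalley basis give
\[
(\ad e_{i_p})^{(m_p)}\cdots(\ad e_{i_1})^{(m_1)}f_\theta=\pm f_r\qquad(i_1,\dots,i_p\in I).
\]
Put
\[
Y=E_{i_p}^{(m_p)}\cdots E_{i_1}^{(m_1)}E_0,\qquad Z=E_rY.
\]
Their contents are $\delta-\alpha_r$ and $\delta$. In a level zero $\g$-module, we have
\begin{equation}\label{eq:Y}
[Y]v=\pm(f_r\ot t)v\quad\text{whenever }\no^+v=0.
\end{equation}
We normalize the shift so that $Z$ is the image of an idempotent $\iota\in R(\delta)$ of degree $0$ on a single word. Let $y$ be the dot on the first factor $E_r$ of $Z$, and put $H=\Omega(Z)$.

\begin{lem}\label{lem:H}\
\begin{enumerate}
\item There is an isomorphism $\phi:F_ru\to Yu$ in $\mc G$.
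\item The space $H$ has a basis $\zeta_1,\dots,\zeta_s$, where $\zeta_k$ has all letters in the $k$-th factor, and $y\zeta_k=z_k^{d_r}\zeta_k$.
\item An element $\psi\in\iota R(\delta)\iota$ of degree $d$ acts on $H$ by a scalar multiple of $y^{d/2d_r}$ if $d\in2d_r\Z_+$, and by zero otherwise.
\end{enumerate}
\end{lem}
\pf The letter $0$ occurs once in $Y$ and once in $Z$. A factor which receives some letters, but not the letter $0$, has weight greater than $\varpi_r$ and so vanishes. Thus in $Yu$ and $Zu$ all letters go to one factor. For (1) and (2) we may therefore assume $s=1$.

In that case $\varpi_r+\alpha_r$ and $\varpi_r-2\alpha_r$ are not weights. So $F_r$ is an equivalence from weight $\varpi_r$ to weight $\varpi_r-\alpha_r$, and $Yu$ is a direct sum of copies of $F_ru$. The form $\langle[M],[N]\rangle=\dim\Hom(M,N)$ makes $e_i$ and $f_i$ adjoint. By \eqref{eq:Y},
\[
\dim\End(Yu)=\big\langle[u],(e_r\ot t^{-1})(f_r\ot t)[u]\big\rangle=\langle[u],h_r[u]\rangle=1.
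\]
Hence $Yu\cong F_ru$ and $Zu\cong E_rF_ru\cong u$. Only the summands at the vertex $(r,z_1^{d_r})$ contribute to $E_rF_ru$, and this gives the eigenvalue of $y$.

For (3), let $\kappa$ be the scalar by which $\psi_1$ acts on the image of $\iota_1$. By \eqref{eq:scale}, $\psi\zeta_k=\kappa z_k^{d/2}\zeta_k$. If $d<0$, then $\psi$ is nilpotent, so $\kappa=0$. This finishes the proof when $d_r=1$.

Let $d_r=\ell>1$, and let $\omega$ be a primitive $\ell$-th root of unity. The map $(i,c)\mapsto(i,\omega^{d_i}c)$ is an automorphism of the quiver for $C=1$, and it fixes $(r,1)$ and $(0,1)$. It therefore preserves the maximal ideal $\mc J$ of Proposition \ref{prop:fund}(3). By \eqref{eq:scale} it fixes $\iota_1$ and multiplies $\psi_1$ by $\omega^{\pm d/2}$. Since $\psi_1-\kappa\iota_1$ acts on $u$ by zero, we get $\kappa=\omega^{\pm d/2}\kappa$. So $\kappa=0$ unless $\ell$ divides $d/2$. \qed

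\subsection{The action on $H^{\ot m}$}
Let $\hat\tau\in R(2\delta)$ be the crossing of two adjacent blocks of strands, each of content $\delta$. Its degree is $-(\delta,\delta)=0$. Put $\mathsf t=(\iota\ot\iota)\hat\tau(\iota\ot\iota)\in\End(Z^2)$. On $\Omega(Z^m)=H^{\ot m}$, we write $y_a$ for $y$ acting on the $a$-th factor, and $\mathsf t_a$ for $\mathsf t$ acting on the factors $a$ and $a+1$.

\begin{lem}\label{lem:mackey}\
\begin{enumerate}
\item Let $\psi$ be a 2-endomorphism of $Z^m1_\lambda$ of degree $d$. Then $\Omega(\psi)$ is a linear combination of operators
\[
y_1^{k_1}\cdots y_m^{k_m}\,\mathsf t_{a_1}\cdots\mathsf t_{a_p}\qquad\text{with }\ 2d_r(k_1+\cdots+k_m)\le d.
\]
If $m=2$, we may take $p\le1$.
\item On $H^{\ot2}$ we have $\mathsf ty_1-y_2\mathsf t\in\C y_1+\C y_2$.
\end{enumerate}
\end{lem}
\pf Elements of $\End(1_\lambda)$ have non-negative degree and act on $u$ by scalars. By (U2) we may thus assume $\psi\in R$. Let $S=R(\delta)^{\ot m}$, with unit $\mathbf 1$. The $S$-bimodule $\mathbf 1R(m\delta)\mathbf 1$ is generated by the elements $\tau_w1_\nu$, where $w$ runs over the minimal double coset representatives. The reduced expression of $w$ may be chosen freely for each $\nu$. This is the Mackey filtration \cite[Proposition 2.18]{KL1}.

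Regard $\tau_w1_\nu$ as a diagram of strands. Let $D_j$ be the set of strands which start in the $j$ rightmost blocks, and let $D'_j$ be the set of those which end there. Let $D$ be $D_j\cap D'_k$ or $D_j\cup D'_k$. Moving $D$ to the right of all other strands inverts only pairs which $w$ inverts. So $w$ has a reduced expression in which, at some height, the strands of $D$ are the rightmost ones. If the content of $D$ is not $\le0$, this $\tau_w1_\nu$ acts on $u$ by zero, since all weights of $\mc G$ are $\le\lambda$.

Suppose that this happens for no $D$. The contents of $D_j\cap D'_k$ and $D_j\cup D'_k$ add up to $(j+k)\delta$, so both lie in $\Z\delta$. By inclusion-exclusion, the strands which join any two given blocks have content in $\Z\delta$. Hence $w$ permutes the blocks. Thus $\mathbf 1R(m\delta)\mathbf 1$ acts through the span of the $S\hat\tau_{a_1}\cdots\hat\tau_{a_p}S$, with $s_{a_1}\cdots s_{a_p}$ a reduced expression in the symmetric group on $m$ letters.

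For $m=2$ and homogeneous $\psi',\psi''\in R(\delta)$, the element
\[
\hat\tau(\psi'\ot\psi'')-(\psi''\ot\psi')\hat\tau
\]
lies in the sub-bimodule generated by shorter $\tau_w$. So it acts as an element of $S$ of the same degree. Together with Lemma \ref{lem:H}(3), this gives (2).

For general $m$, we use this relation to move elements of $S$ to the left and to insert $\iota^{\ot m}$ between the $\hat\tau_a$. The error terms have fewer factors $\hat\tau_a$. By induction on $p$, the operator $\Omega(\psi)$ is a combination of operators $(\psi^1\ot\cdots\ot\psi^m)\mathsf t_{a_1}\cdots\mathsf t_{a_p}$, where the $\psi^j\in\iota R(\delta)\iota$ are homogeneous of total degree $d$. Now (1) follows from Lemma \ref{lem:H}(3). \qed

\begin{lem}\label{lem:flip}
The scalars $\gamma_{kl}$ can be chosen so that $\mathsf t$ acts on $H\ot H$ as a linear combination of the identity and the flip, and the flip is $\Omega(\mathsf p)$ for a 2-endomorphism $\mathsf p$ of $Z^2$ of degree $0$.
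\end{lem}
\pf If $s=1$, take $\mathsf p=1$. Let $s\ge2$, and start with all $\gamma_{kl}=1$. Since $\mathsf t$ preserves the number of letters in each factor,
\[
\mathsf t(\zeta_k\ot\zeta_l)=g_{kl}\,\zeta_l\ot\zeta_k+b_{kl}\,\zeta_k\ot\zeta_l\quad(k\ne l),\qquad\mathsf t(\zeta_k\ot\zeta_k)=b'\,\zeta_k\ot\zeta_k.
\]
Here $b'$ does not depend on $k$, by \eqref{eq:scale}. By Lemma \ref{lem:mackey}(2), $\mathsf ty_1-y_2\mathsf t=by_1+b''y_2$ for some scalars $b,b''$. Applying this to $\zeta_k\ot\zeta_k$ gives $b''=-b$. The eigenvalues of $y$ are distinct, so applying it to $\zeta_k\ot\zeta_l$ then gives $b_{kl}=b$.

A product of crossings $\td\tau$ between the factors $k$ and $l$ sends $\zeta_k\ot\zeta_l$ to $\zeta_l\ot\zeta_k$. By Lemma \ref{lem:furl}, this map is induced by an element of $R$. So $g_{kl}\ne0$ by Lemma \ref{lem:mackey}(1).

By Lemma \ref{lem:mackey}(1) with $d=0$, we have $(\mathsf t-b)^2=p(\mathsf t-b)+p'$ on $H\ot H$ for some scalars $p,p'$. Applying this to $\zeta_k\ot\zeta_l$ gives $p=0$ and $p'=g_{kl}g_{lk}$. Applying it to $\zeta_k\ot\zeta_k$ gives $p'=g^2$, where $g=b'-b$. Hence $g\ne0$, and the scalars $\gamma_{kl}=g/g_{kl}$ satisfy $\gamma_{kl}\gamma_{lk}=1$.

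Introducing these scalars conjugates the action of $R$ on $\bigoplus_\nu E_\nu u$ by a diagonal operator. On a given distribution of letters, this operator is the product of the $\gamma_{kl}$ over the pairs of letters $0$ which lie, from left to right, in factors $k>l$. The conjugation multiplies $g_{kl}$ by $\gamma_{kl}$ and does not change $b$ or $b'$. So now $\mathsf t$ acts as $b+g\cdot\mathrm{flip}$, and we take $\mathsf p=(\mathsf t-b)/g$. \qed

\begin{ex}
In type $A_1^{(1)}$ we have $Y=E_0$, $Z=E_1E_0$ and $\hat\tau=\tau_2\tau_1\tau_3\tau_2$. For $k\ne l$, formula \eqref{eq:furl} gives
\[
\mathsf t(\zeta_k\ot\zeta_l)=\frac{(z_k-z_l)^2}{(z_l-z_k)^2}\,\zeta_l\ot\zeta_k+\frac{(z_k-z_l)(z_l-z_k)}{(z_k-z_l)^2}\,\zeta_k\ot\zeta_l.
\]
Also $b'=0$, because $E_0^2u=0$ in $\mc L$. So $\mathsf p=\mathsf t+1$, and we may keep $\gamma_{kl}=1$.
\end{ex}

\subsection{The 2-representation $\mc W^{(r)}_s$}
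Fix $\gamma_{kl}$ as in Lemma \ref{lem:flip} and $\phi$ as in Lemma \ref{lem:H}(1). We define
\[
\mc W=\gr\big(\mc G,u,\{\phi,\phi^{-1}\}\big).
\]
Its weights are $\le\lambda$, every object is a summand of some $Xu$, and $Yu\cong F_ru$ in $\mc W$.

\begin{thm}\label{thm:nonzero}
The object $u$ of $\mc W$ is non-zero.
\end{thm}
\pf By Section \ref{subsec:gr}, we must show that every composite $u\to u$ of negative degree vanishes in $\mc G$. Put
\[
v=(E_r\phi)\circ\eta':u\to Zu,\qquad v^*=\vep\circ(E_r\phi^{-1}):Zu\to u.
\]
By (U1) both have degree $d_r(1-s)$. Conversely,
\[
\phi=(\vep'Y)\circ(F_rv),\qquad\phi^{-1}=(F_rv^*)\circ(\eta Y),
\]
where $\vep'$ and $\eta$ have degree $d_r(s-1)$. So every composite can be written, with the same total degree, in terms of 2-morphisms and of morphisms $Mv$ and $Mv^*$.

We regard $v$ as a vector of $H$ and $v^*$ as a linear form on $H$. By naturality of the dot, $v^*(y^kv)=\vep\circ x^k\circ\eta'$. This is a 2-endomorphism of $1_\lambda$ of degree $2d_r(k+1-s)$. Hence (U2) gives
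\begin{equation}\label{eq:vanish}
v^*(y^kv)=0\qquad(0\le k<s-1).
\end{equation}

For a 2-morphism $\psi:M\to M'$, naturality gives
\[
(M'v)\circ\psi=(\psi Z)\circ(Mv),\qquad\psi\circ(Mv^*)=(M'v^*)\circ(\psi Z).
\]
Since $\Omega(\mathsf p)$ is the flip, we also have
\[
v\circ v^*=(Zv^*)\circ\mathsf p\circ(Zv).
\]
Indeed, both sides send $f\in H$ to $v^*(f)v$, and $Zu$ is a sum of copies of $u$. These three rules preserve the total degree. They let us move all factors $v$ to the beginning of a composite and all factors $v^*$ to its end.

So a composite $u\to u$ of degree $d$ takes the form
\[
v^*\circ Zv^*\circ\cdots\circ Z^{m'-1}v^*\circ\psi\circ Z^{m-1}v\circ\cdots\circ Zv\circ v,
\]
where $\psi:Z^m\to Z^{m'}$ is a homogeneous 2-morphism. By (U2) it vanishes unless $m=m'$. In that case it equals
\[
(v^*)^{\ot m}\big(\Omega(\psi)\,v^{\ot m}\big),\qquad\text{where }\deg\psi=d+2md_r(s-1).
\]

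By Lemma \ref{lem:flip}, each $\mathsf t_a$ multiplies $v^{\ot m}$ by a scalar. By Lemma \ref{lem:mackey}(1), our composite is therefore a linear combination of products $\prod_{a=1}^mv^*(y^{k_a}v)$ with $2d_r\sum_ak_a\le\deg\psi$. If $d<0$, then $\sum_ak_a<m(s-1)$. So some $k_a$ is less than $s-1$, and each product vanishes by \eqref{eq:vanish}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Put $K=K(\mc W)$ and $K'=U(L\go)[u]\subset K$. By Theorem \ref{thm:nonzero}, $u$ is indecomposable and $[u]\ne0$.

\smallskip
\emph{Step 1: $\dim K'\le\dim W^{(r)}_{s,a}$.} Since $K$ is integrable with weights $\le\lambda$, the vector $[u]$ is killed by $L\no^+$, by $f_r^{s+1}$, and by $f_i\ot t^k$ for $i\in I\setminus\{r\}$. By \eqref{eq:Y} and the isomorphism $Yu\cong F_ru$, there is a sign $\epsilon$ with
\[
(f_r\ot(t-\epsilon))[u]=0.
\]
Applying the $e_i\ot t^k$ to these relations shows that $L\ho$ acts on $[u]$ through evaluation at $t=\epsilon$. Applying $L\ho$ then shows that $f_r\ot(t-\epsilon)\C[t^{\pm1}]$ kills $[u]$. In particular
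\begin{equation}\label{eq:lines}
\dim K'_\lambda=\dim K'_{\lambda-\alpha_r}=1.
\end{equation}
Taking commutators, we see that the ideal $\go\ot(t-\epsilon)^N\C[t^{\pm1}]$ kills $[u]$ for large $N$, and hence kills $K'$. So $K'=U(\go[t])[u]$. In the variable $t-\epsilon$, the vector $[u]$ satisfies the relations of Proposition \ref{prop:KR}(2). This proves the inequality.

\smallskip
\emph{Step 2: $K=K'$.} Let $X$ be a word such that $Xu$ has weight $\lambda$. Then $[Xu]\in\C[u]$ by \eqref{eq:lines}, so $Xu$ is a direct sum of shifts of $u$. Hence $K_\lambda=K'_\lambda$.

Suppose that $K\ne K'$, and let $\mu$ be a maximal weight of $K/K'$. Then $\mu$ is dominant and $\mu<\lambda$. A non-zero form $\xi$ on $(K/K')_\mu$ vanishes on $L\no^-K$. Choose an indecomposable $M$ with $\xi([M])\ne0$. By Lemma \ref{lem:ext}, $M$ is not a summand of any $Xu$. This contradicts the definition of $\mc W$.

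\smallskip
\emph{Step 3.} By Steps 1 and 2, $\mc W$ has finitely many indecomposable objects up to shift. Let $A^{(r)}_s$ be the opposite of the endomorphism algebra of their direct sum. Then $\mc W\simeq A^{(r)}_s\text{-gproj}$.

The group $K_0(\mc W)$ is free over $\Z[q^{\pm1}]$, and it specializes to $K$ at $q=1$. So the $U_q(\g)$-module $V=\bk\ot K_0(\mc W)$ has the same character as $K$. It is generated by $[u]$, since $K$ is. Hence $V$ has a simple quotient of highest weight $\lambda$. By \eqref{eq:lines} and Proposition \ref{prop:KR}(1), this quotient is some $W^{(r)}_{s,a}$. By Step 1, it is all of $V$. \qed

\section{Positive bases and crystals}\label{sec:app}

Put $A=A^{(r)}_s$. The biadjoint functors $E_i$, $F_i$ $(i\in\hat I)$ extend to exact functors on the category $A\text{-gmod}$ of finite-dimensional graded $A$-modules. The Cartan map from $K_0(A\text{-gproj})$ to $K_0(A\text{-gmod})$ is non-zero and commutes with these functors. Both groups have the same rank, so by Theorem \ref{thm:main} this map is an isomorphism over $\bk$.

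\begin{cor}\label{cor:pos}
The indecomposable projective $A$-modules and the simple $A$-modules give two bases of $W^{(r)}_{s,a}$. On each of them, all $e_i^{(m)}$ and $f_i^{(m)}$ $(0\le i\le n)$ act by matrices with entries in $\Z_+[q,q^{-1}]$. The second basis is perfect in the sense of \cite{BK}.
\end{cor}
\pf The matrix entries are graded multiplicities. Perfectness is \cite[Proposition 5.20]{CR}; see also \cite[Section 4]{BD}. \qed

\medskip
Let $\mathbf B^{(r)}_s$ be the set of simple graded $A$-modules, up to isomorphism and shift. It is a crystal, with $\td e_iS$ and $\td f_iS$ the heads of $E_iS$ and $F_iS$.

\begin{cor}\label{cor:crystal}
The crystal $\mathbf B^{(r)}_s$ is finite and connected. For each proper subset $J\subset\hat I$, its restriction to $J$ is the crystal of $W^{(r)}_{s,a}$ as a $U_q(\g_J)$-module.
\end{cor}
\pf The second assertion holds for any perfect basis \cite{BK}, so the crystal is regular. Each connected component then contains an extremal element \cite{AK}, which we may take to be a simple module $S$ of dominant weight $\mu$. Let $M$ be its projective cover. If $E_iS'=0$ for a simple module $S'$ of weight $\nu$, then $F_i^{(\nu(h_i))}S'$ is simple, and likewise with $E_i$ and $F_i$ exchanged. So the translates of $\delta_M$ correspond to the Weyl group orbit of $S$, and they satisfy \eqref{eq:ext}. Thus $\delta_M$ is extremal, and Lemma \ref{lem:ext} forces $\mu=\lambda$. There is only one simple module of weight $\lambda$. \qed

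\medskip
Finally suppose that $a_r=1$. In types $A_n^{(1)}$ and $D_n^{(1)}$ these are the nodes studied in \cite{JKP}.

\begin{cor}\label{cor:min}
If $a_r=1$, then $\mc W^{(r)}_s$ is equivalent, as a 2-representation of $\go$, to the category of graded projective modules over the cyclotomic quiver Hecke algebra $R^{s\varpi_r}$ of $\go$. Hence the action of $\go$ on the latter category extends to $\g$. For every word $X$ in the $F_i$ $(i\in I)$, we have $E_0(Xu)\cong X(E_0u)$.
\end{cor}
\pf In this case $W^{(r)}_{s,a}$ is irreducible over $U_q(\go)$ \cite{Ch}. Since $\End(u)=\C$, the equivalence follows from Rouquier's uniqueness theorem for minimal categorifications \cite{R08,R12}. The last isomorphism is a composite of the maps $\sigma_{0i}$. \qed

\medskip
Thus for $a_r=1$ the functors $E_i$ $(i\in I)$ are restrictions. The functor $E_0$ is convolution with the fixed module $E_0u$ of weight $s\varpi_r-\theta$, followed by passage to the cyclotomic quotient. This is the categorical counterpart, at finite $s$, of the derivations and the multiplication operator in \cite{JKP}.

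\begin{rem}
We have not constructed a crystal lattice. So we do not claim that the bases of Corollary \ref{cor:pos} are global crystal bases, or that $\mathbf B^{(r)}_s$ comes from a crystal base in the sense of Kashiwara. We also leave open the twisted types, and the passage to the limit $s\to\infty$, which should categorify the prefundamental representations at every node.
\end{rem}

\end{document}
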